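\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\title{Sumsets inside the badly approximable numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\vre}{\varepsilon}
\newcommand{\sm}{\smallsetminus}
\newcommand{\hT}{\widehat{T}}
\newcommand{\bX}{\overline{X}}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}

\begin{document}

\begin{abstract}
We prove that the set of badly approximable numbers contains no sumset
$A+A$ with $A$ a Borel set of positive Hausdorff dimension, and that it
is null for every convolution of measures whose dimensions add up to
more than one. No invariance or self-similarity is assumed. The proof
rests on a rigidity theorem for families of measures on
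$\SL(2,\R)/\Gamma$ driven by a digit process of positive entropy. As an
application we treat numbers whose binary digits are supported on an
arbitrary set of positive upper density.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Bad$ be the set of real numbers $s$ for which there is $c>0$ with
$|s-j/q|\ge c/q^2$ for all $j\in\Z$ and $q\in\N$. These are the
irrationals with bounded partial quotients. The set $\Bad$ has Lebesgue
measure zero and full Hausdorff dimension.

Hall \cite{Hall} showed that $\Bad+\Bad=\R$. Our subject is the opposite
inclusion: how much additive structure fits inside $\Bad$? Countable
structure meets no obstruction. By work of Davenport \cite{Davenport}
and Schmidt \cite{Schmidt}, for each countable set $B$ there is a set
$A$ of dimension one with $A+B\subset\Bad$. Erd\H{o}s and Volkmann
\cite{EV} constructed Borel subgroups of $\R$ of every dimension between
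$0$ and $1$, and one may ask whether such a group can have all its
irrational elements in $\Bad$. We show that it cannot, and that a single
addition is enough to leave $\Bad$. Throughout, $\dim$ denotes Hausdorff
dimension.

\begin{thm}\label{thm:sets}
Let $A\subset\R\sm\{0\}$ be a Borel set with $\dim A>0$. Then each of
the sets $A+A$, $A-A$, $A\cdot A$ and $A/A$ contains an irrational
number which is not badly approximable. In particular, a Borel subgroup
of $\R$ or of $\R^\times$ whose irrational elements are all badly
approximable has dimension zero.
\end{thm}

We will deduce this from a statement about measures and bounded
geodesics. Let $\Gamma$ be a non-uniform lattice in $G=\SL(2,\R)$, put
$X=G/\Gamma$, and write
$$
a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix}.
$$
For $p\in X$ set
$$
B(p)=\big\{s\in\R:\ \{a_tu_sp:t\ge0\}\text{ is relatively compact}\big\}.
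$$
When $\Gamma=\SL(2,\Z)$ and $p$ is the identity coset, $B(p)=\Bad$
\cite{Dani85}.

For a Borel probability measure $\mu$ on $[0,1)$ let
$\dim\mu=\inf\{\dim E:\mu(E)>0\}$. Let $H_k(\mu)$ be the entropy, to
base $2$, of the partition into dyadic intervals of length $2^{-k}$. The
number
$$
e_{k,L}(\mu)=\frac{H_{k+L}(\mu)-H_k(\mu)}{L}\in[0,1]
$$
records how much $\mu$ branches between the scales $2^{-k}$ and
$2^{-k-L}$. Say that $\mu$ and $\mu'$ have \emph{overlap at least
$\kappa$} if there is a sequence $n_j\to\infty$ such that
\begin{equation}\label{eq:overlap}
\limsup_{L\to\infty}\ \liminf_{j\to\infty}\ \frac1{n_j}
\sum_{k<n_j}e_{k,L}(\mu)\,e_{k,L}(\mu')\ \ge\ \kappa .
\end{equation}
Call a $C^1$ function $f:[0,1]^r\to\R$ \emph{admissible} if none of its
first partial derivatives has a zero.

\begin{thm}\label{thm:precise}
Let $p\in X$. Below, all measures are Borel probability measures on
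$[0,1)$, and $f$ is an admissible function of the appropriate number of
variables.
\begin{itemize}
\item[(i)] If $\mu$ and $\mu'$ have overlap at least $\kappa$, then
$(\mu\times\mu')\big(f^{-1}B(p)\big)\le1-\kappa$.
\item[(ii)] For every $\mu$ one has
$(\mu\times\mu)\big(f^{-1}B(p)\big)\le1-(\dim\mu)^2$.
\item[(iii)] If $\dim\mu_1+\dots+\dim\mu_r>1$, then
$(\mu_1\times\dots\times\mu_r)\big(f^{-1}B(p)\big)=0$.
\item[(iv)] If $A\subset\R$ is compact and
$\{a_tu_sp: t\ge0,\ s\in A+A\}$ is relatively compact, then $A$ has
Assouad dimension zero.
\end{itemize}
\end{thm}

By (iii), the $r$-fold convolution of any measure $\mu$ gives $\Bad$
zero mass once $r\dim\mu>1$. This holds even when the convolution is
itself of small dimension. Part (i) has the following consequence for
digit expansions.

\begin{cor}\label{cor:digits}
Let $S\subset\N$ have positive upper density, and let $\vre_n$, $n\in S$,
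be independent and uniformly distributed in $\{0,1\}$. For any real
numbers $b\ne0$ and $b'$, the number
$$
b'+b\sum_{n\in S}\vre_n2^{-n}
$$
is almost surely not badly approximable.
\end{cor}

Some regularity of $A$ is needed in Theorem \ref{thm:sets}. Under the
continuum hypothesis there is a subfield of $\R$ of dimension one with
all its irrational elements in $\Bad$; see \S\ref{sec:appl}. Our method
has two limitations. It does not decide whether $A+B\subset\Bad$ is
possible for two unrelated sets of small positive dimension, since they
may branch at disjoint sets of scales. For the same reason we do not
know whether the bound in (ii) can be replaced by $0$ when $\dim\mu>0$.

\medskip

A fractal measure may well live on $\Bad$, and may even do so while
having polynomial Fourier decay \cite{Kaufman}. The closest earlier
results showing that $\Bad$ is null for a fractal measure rely on its
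dynamical origin. Einsiedler, Fishman and Shapira \cite{EFS} treated
ergodic measures of positive dimension invariant under multiplication by
an integer. Simmons and Weiss \cite{SW} treated self-similar measures
and certain M\"obius systems, and Prohaska and Sert \cite{PS} extended
their method to Markov constructions. B\'enard, He and Zhang \cite{BHZ}
proved the full Khintchine dichotomy for self-similar measures. These
theorems give Corollary \ref{cor:digits} for periodic $S$. They do not
apply to an arbitrary set of positive dimension, and to our knowledge
Theorem \ref{thm:sets} is the first result of this kind for such sets.

In those works the invariance of the measure provides a higher rank
action or a random walk. Here the two summands are given different
roles. The binary digits of the first drive a process on $X$, while the
second produces a measure on $X$ which this process transports. The
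passage to a stationary limit follows Furstenberg \cite{Furstenberg} and
Hochman and Shmerkin \cite{HS}. The limit is then classified by a drift
argument built from three known ideas. The shearing of nearby horocycles
is Ratner's \cite{Ratner}. The comparison of leafwise measures along the
fibres of a non-invertible map is due to Benoist and Quint \cite{BQ}.
The use of maximal inequalities to find a usable scale comes from the
low entropy method of Lindenstrauss \cite{Lindenstrauss}.

\section{Terminology}\label{sec:term}

Put $U=\{u_s:s\in\R\}$, $a=a_{\log2}$, and
$$
h_\xi=u_\xi\, a=a\,u_{\xi/2}\qquad(\xi\in\{0,1\}).
$$
Give $X$ the metric $d$ induced by a right-invariant Riemannian metric
on $G$. The group $G$ acts continuously on the one-point
compactification $\bX$. Let $\mathcal M$ be the compact metrizable space
of probability measures on $\bX$, and let
$$
\Omega=\{0,1\}^{\Z_{\ge0}}\times\mathcal M .
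$$
We write its points as $\omega=(\xi_0,\xi_1,\dots;\nu_\omega)$, and think
of $\xi_0$ as the most recent digit. Going back one step defines
continuous maps of $\Omega$ and of $\Omega\times\bX$:
$$
T\omega=(\xi_1,\xi_2,\dots;h_{\xi_0}^{-1}\nu_\omega),\qquad
\hT(\omega,z)=(T\omega,h_{\xi_0}^{-1}z).
$$
By induction,
\begin{equation}\label{eq:iterate}
\hT^n(\omega,z)=\big(T^n\omega,\ u_{-\theta_n(\omega)}a^{-n}z\big),
\qquad \theta_n(\omega)=\sum_{j<n}\xi_j2^{j-n}\in[0,1).
\end{equation}
Each $\eta\in\Omega$ has exactly $2^n$ preimages under $T^n$, and they
are distinguished by the value of $\theta_n$.

Let $P$ be a $T$-invariant probability measure on $\Omega$. For
$\omega\in T^{-n}\eta$, denote by $\pi_n(\omega\,|\,\eta)$ the
conditional probability of $\omega$ given that $T^n\omega=\eta$, and put
$$
q_n(\eta)=\max_{\omega\in T^{-n}\eta}\pi_n(\omega\,|\,\eta),\qquad
I(\omega)=-\log_2\pi_1(\omega\,|\,T\omega).
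$$
The function $I$ is nonnegative and integrable. Let $\Omega_+$ be the
invariant set on which its Birkhoff averages have a positive limit.
Outside $\Omega_+$ we have $I=0$ almost everywhere, so
\begin{equation}\label{eq:determined}
\text{$\xi_0$ agrees a.e.\ on $\Omega\sm\Omega_+$ with a Borel function of
$T\omega$.}
\end{equation}
The chain rule gives
$-\log_2\pi_n(\omega\,|\,T^n\omega)=\sum_{i<n}I(T^i\omega)$, which tends
to infinity on $\Omega_+$. Hence
\begin{equation}\label{eq:spread}
\int_{\Omega_+}q_n^2\,dP
\le\int_{\Omega_+}\sum_{\omega\in T^{-n}\eta}\pi_n(\omega\,|\,\eta)^2\,dP(\eta)
=\int_{\Omega_+}\pi_n(\omega\,|\,T^n\omega)\,dP(\omega)\longrightarrow0 .
\end{equation}

We use leafwise measures, for which see \cite[\S6]{EL} and
\cite[\S\S3--4]{Lindenstrauss}. Let
$m=\int\delta_\omega\times\lambda_\omega\,dP(\omega)$ be a probability
measure on $\Omega\times X$. Let $U$ act on the second factor, and
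suppose that $m$-almost no point is $U$-periodic. There is then a
measurable family of Radon measures $\sigma_{\omega,z}$ on $\R$,
normalized by $\sigma_{\omega,z}([-1,1])=1$, which describes $m$ along
the orbits $r\mapsto(\omega,u_rz)$. It has the following properties.
\begin{itemize}
\item[(L1)] On a conull set, $\sigma_{\omega,z}$ is proportional to the
translate of $\sigma_{\omega,u_rz}$ by $r$ whenever both $(\omega,z)$
and $(\omega,u_rz)$ belong to that set.
\item[(L2)] For almost every $\omega$, the map
$z\mapsto\sigma_{\omega,z}$ is the essentially unique family of leafwise
measures of $\lambda_\omega$.
\item[(L3)] If almost every $\sigma_{\omega,z}$ is a multiple of
Lebesgue measure, then almost every $\lambda_\omega$ is $U$-invariant.
\end{itemize}
We also need Dani's theorem \cite{Dani78, DS}: an ergodic $U$-invariant
probability measure on $X$ is either Haar measure or is carried by a
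periodic orbit.

Finally, write traceless matrices as
$w=\left(\begin{smallmatrix}w_0&w_+\\ w_-&-w_0\end{smallmatrix}\right)$,
with $\|w\|=\max(|w_+|,|w_0|,|w_-|)$. The entries of
$w'=\Ad(a^nu_\theta)w$ are
\begin{equation}\label{eq:Ad}
w'_+=2^n(w_+-2\theta w_0-\theta^2w_-),\qquad
w'_0=w_0+\theta w_-,\qquad w'_-=2^{-n}w_- .
\end{equation}
In particular $\|w\|/4\le\|\Ad(u_\theta)w\|\le4\|w\|$ for
$|\theta|\le1$.

\section{From positive entropy to Haar measure}

The following theorem is the dynamical input for Theorem
\ref{thm:precise}. It places no independence or Markov assumption on the
digits.

\begin{thm}\label{thm:rigidity}
Let $P$ be a $T$-invariant probability measure on $\Omega$. For
$P$-almost every $\omega\in\Omega_+$, the non-atomic part of
$\nu_\omega|_X$ is a multiple, possibly zero, of Haar measure.
\end{thm}

\noindent{\bf Proof.}
The mass of the non-atomic part is a $T$-invariant function. Restricting
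$P$ to an invariant set does not change the probabilities $\pi_n$ on
that set. So we may assume that $P(\Omega_+)=1$ and that this mass is
almost surely positive. Let $\lambda_\omega$ be the normalized
non-atomic part. Then $\lambda_\omega=h_{\xi_0}\lambda_{T\omega}$, and
therefore $m=\int\delta_\omega\times\lambda_\omega\,dP$ is
$\hT$-invariant.

Let $\mathcal G_n$ be the decreasing sequence of $\sigma$-algebras
generated by the maps $\hT^n$. The conditional measure of $m$ given that
$\hT^n(\omega,z)=(\eta,v)$ is
\begin{equation}\label{eq:conditional}
\sum_{\omega'\in T^{-n}\eta}\pi_n(\omega'\,|\,\eta)\,
\delta_{(\omega',\,a^nu_{\theta_n(\omega')}v)} .
\end{equation}
The weights do not depend on $v$. This will allow us to move two points
of $X$ by the same random choice of digits.

We will use one observation three times:
\begin{equation}\label{eq:scaling}
\begin{gathered}
\text{if $\psi:\Omega\times X\to[0,\infty]$ is measurable and
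$\psi=2^{\pm1}\,\psi\circ\hT$ a.e.,}\\
\text{then $\psi\in\{0,\infty\}$ a.e.}
\end{gathered}
\end{equation}
Indeed, the distribution of $\psi$ is then invariant under doubling.

\begin{claim}\label{cl:orbits}
Almost no point is $U$-periodic, and almost every $\lambda_\omega$ gives
zero mass to each $U$-orbit.
\end{claim}

Since $h_\xi u_rh_\xi^{-1}=u_{2r}$, the first assertion is
\eqref{eq:scaling} applied to the period. For the second, put
$$
M_r(\omega)=\sup_{z\in X}\lambda_\omega(\{u_sz:0\le s\le r\}).
$$
As $\lambda_\omega$ is a non-atomic probability measure,
$M_r(\omega)\to0$ when $r\to0$. But
$M_1(\omega)=M_{2^{-n}}(T^n\omega)$, so $M_1$ has the same distribution
as $M_{2^{-n}}$ for every $n$. Thus $M_1=0$ almost everywhere, which
proves the claim.

\medskip

The leafwise measures $\sigma_\zeta$, $\zeta\in\Omega\times X$, are now
defined. By (L2), almost everywhere
\begin{equation}\label{eq:equivariance}
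\text{$\sigma_\zeta$ is proportional to the image of $\sigma_{\hT\zeta}$
under $r\mapsto2r$.}
\end{equation}
Let $\Sigma(\zeta)$ be the closed group of those $r\in\R$ for which the
translate of $\sigma_\zeta$ by $r$ is proportional to $\sigma_\zeta$.

\begin{claim}\label{cl:drift}
$\Sigma(\zeta)=\R$ for $m$-almost every $\zeta$.
\end{claim}

Suppose that $S=\{\zeta:\Sigma(\zeta)\ne\R\}$ has positive measure. By
\eqref{eq:equivariance} we have $\Sigma(\zeta)=2\Sigma(\hT\zeta)$, so
$S$ is invariant. Applying \eqref{eq:scaling} to the infimum of the
positive elements of $\Sigma(\zeta)$ shows that $\Sigma(\zeta)=\{0\}$
almost everywhere on $S$. Let $m_S$ be the normalized restriction of $m$
to $S$. It is $\hT$-invariant, and its conditional measures are again
given by \eqref{eq:conditional}.

We first choose some large sets. Put $\vre=10^{-3}$. By Lusin's theorem
there is a compact set $Z\subset S$ with $m_S(Z)>1-\vre$ on which
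$\Sigma=\{0\}$, property (L1) holds, and $\zeta\mapsto\sigma_\zeta$ is
continuous for the vague topology. By Doob's maximal inequality,
$$
Z_1=\Big\{\zeta\in Z:\ \sup_{n\ge0}\,
m_S(Z^c\,|\,\mathcal G_n)(\zeta)\le\tfrac14\Big\}
$$
has $m_S(Z_1)\ge1-4\vre$. By \eqref{eq:spread} we can fix $j$ so that
$D=\{\eta:q_j(\eta)\le1/20\}$ satisfies $m_S(D\times X)>1-\vre$.

Let $Q\ne0$ be a real polynomial of degree at most two, and let $\|Q\|$
be the largest absolute value of its coefficients. The set
$\{\theta\in[0,1]:|Q(\theta)|<c\|Q\|\}$ consists of at most two
intervals, each of length $O(\sqrt c)$. Fix $c>0$ so small that this set
always meets at most four dyadic intervals of length $2^{-j}$. For
$n\ge j$, the first $j$ binary digits of $\theta_n(\omega')$ are those
of $\theta_j(T^{n-j}\omega')$. Hence, for almost every $\eta\in D$, all
$n\ge j$ and all $Q$,
\begin{equation}\label{eq:nonconc}
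\pi_n\big(\{\omega':|Q(\theta_n(\omega'))|<c\|Q\|\}\,\big|\,\eta\big)
\le4q_j(\eta)\le\tfrac15 .
\end{equation}

Let $Z_2$ be the set of $\zeta\in S$ such that, for every $N\ge1$,
\begin{equation}\label{eq:maximal}
\#\big\{0\le i<N:\ \hT^i\zeta\notin Z_1\cap(D\times X)\big\}\le N/100 .
\end{equation}
The maximal ergodic theorem gives $m_S(Z_2)\ge1-500\vre=1/2$. We remove
a null set from $Z_2$, so that all the almost sure statements above hold
at the forward iterates of its points, and at their preimages of
positive conditional probability.

Choose $\omega$ for which $F=\{z:(\omega,z)\in Z_2\}$ has positive
$\lambda_\omega$-measure, and choose $z\in F$ in the support of
$\lambda_\omega|_F$. By Claim \ref{cl:orbits}, $z$ is a limit of points
$$
y=\exp(w)z\in F,\qquad (w_0,w_-)\ne(0,0),\qquad w\to0 .
$$
Fix such a $y$ with $w$ small. Denote by $z_\ell$ and $y_\ell$ the
second coordinates of $\hT^\ell(\omega,z)$ and $\hT^\ell(\omega,y)$. By
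\eqref{eq:iterate},
$$
y_\ell=\exp(w^{(\ell)})z_\ell,\qquad
w^{(\ell)}=\Ad\big(u_{-\theta_\ell(\omega)}a^{-\ell}\big)w .
$$
Put $\rho(\ell)=\max(|w_0|,2^\ell|w_-|)>0$. Then $\|w^{(\ell)}\|$ is
within a factor $4$ of $\max(\rho(\ell),2^{-\ell}|w_+|)$.

Next we select a scale. Define integers $n(\ell)$ and $k(\ell)$ by
$$
\tfrac12<2^{n(\ell)}\rho(\ell)\le1,\qquad k(\ell)=\ell-n(\ell).
$$
Since $\rho(\ell)\le\rho(\ell+1)\le2\rho(\ell)$, the function $k$
increases by $1$ or $2$ at each step. Let $N$ be the least $\ell\ge0$
with $k(\ell)\ge0$. Then $k(N)\le1$, and $N\ge n(0)/2$ tends to infinity
as $w\to0$. For $N\le\ell\le3N/2$ we have
$$
0\le k(\ell)\le N+1,\qquad n(\ell)\ge N/2-1,\qquad
\rho(\ell)>2^{-N-1}\ge2^{-\ell}|w_+| .
$$
The last inequality shows that
\begin{equation}\label{eq:size}
\rho(\ell)/4\le\|w^{(\ell)}\|\le4\rho(\ell).
\end{equation}
There are more than $N/2$ integers $\ell$ in this range, and $k$ is
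injective. By \eqref{eq:maximal}, at most $(3N/2+1)/100+2(N+2)/100$ of
them fail one of the conditions
$$
T^\ell\omega\in D,\qquad
\zeta:=\hT^{k(\ell)}(\omega,z)\in Z_1,\qquad
\tilde\zeta:=\hT^{k(\ell)}(\omega,y)\in Z_1 .
$$
Fix an $\ell$ satisfying all three, and write $k=k(\ell)$ and
$n=n(\ell)$. The points $\zeta$ and $\tilde\zeta$ lie in $Z$ and have
the same first coordinate. Since $k\le\ell$, their displacement
satisfies $\|w^{(k)}\|\le4\max(2^{-n},|w_+|)$. Uniform continuity on $Z$
now shows that
\begin{equation}\label{eq:close}
\text{the distance between $\sigma_\zeta$ and $\sigma_{\tilde\zeta}$ tends
to $0$ as $w\to0$.}
\end{equation}

Now choose new digits. Pick $\omega'$ at random according to
$\pi_n(\,\cdot\,|\,T^\ell\omega)$, and put
$$
\theta=\theta_n(\omega'),\qquad z'=a^nu_\theta z_\ell,\qquad
y'=a^nu_\theta y_\ell .
$$
By \eqref{eq:conditional} and the definition of $Z_1$, each of the
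points $(\omega',z')$ and $(\omega',y')$ lies in $Z$ with probability at
least $3/4$. Apply \eqref{eq:nonconc} to
$$
Q(\theta)=w^{(\ell)}_+-2\theta w^{(\ell)}_0-\theta^2w^{(\ell)}_-,
$$
for which $\|Q\|\ge\|w^{(\ell)}\|$. Since
$\frac14+\frac14+\frac15<1$, there is an $\omega'$ for which both points
lie in $Z$ and $|Q(\theta)|\ge c\|w^{(\ell)}\|$. By \eqref{eq:Ad} and
\eqref{eq:size}, we then have $y'=\exp(w')z'$ with
$$
c/8\le|w'_+|\le16,\qquad |w'_0|,\,|w'_-|\le16\cdot2^{-n}.
$$
Moreover $(\omega',z')$ and $\zeta$ have the same image under $\hT^n$.
So \eqref{eq:equivariance} and the normalization give
$\sigma_{\omega',z'}=\sigma_\zeta$. In the same way
$\sigma_{\omega',y'}=\sigma_{\tilde\zeta}$.

Let $w\to0$, so that $n\to\infty$, and pass to a convergent subsequence
in $Z$. We obtain two points $(\omega^*,z^*)$ and $(\omega^*,u_rz^*)$ of
$Z$ with $c/8\le|r|\le16$. By \eqref{eq:close} and continuity, they have
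the same leafwise measure. Property (L1) then gives
$r\in\Sigma(\omega^*,z^*)=\{0\}$. This contradiction proves the claim.

\medskip

By Claim \ref{cl:drift}, almost every $\sigma_\zeta$ is proportional to
$e^{\beta(\zeta)s}\,ds$ for some real $\beta(\zeta)$. From
\eqref{eq:equivariance} we get $\beta=\frac12\beta\circ\hT$, so
$\beta=0$ by \eqref{eq:scaling}. By (L3), almost every $\lambda_\omega$
is $U$-invariant. It gives zero mass to the set of periodic points, by
Claim \ref{cl:orbits}. Dani's theorem shows that it is Haar measure.
\qed

\section{From sumsets to invariant measures}

\noindent{\bf Proof of Theorem \ref{thm:precise}.}
The main work is in part (i). Conjugation by $\operatorname{diag}(1,-1)$
fixes $a_t$, sends $u_s$ to $u_{-s}$, and takes $\Gamma$ to another
non-uniform lattice. So we may assume that $f_x=\partial f/\partial x$
is positive.

For $x\in[0,1)$ let $\delta_1(x),\delta_2(x),\dots$ be the binary digits
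of $x$, and let $x_k=\sum_{i\le k}\delta_i(x)2^{-i}$. Define
$$
z_k(x,y)=a^k\,a_{-\log f_x(x_k,y)}\,u_{f(x_k,y)}\,p .
$$
The middle factor is chosen so that a digit of $x$ has the same effect
for all $y$. To be precise, use the relation $a_tu_sa_{-t}=u_{e^ts}$ and
the uniform continuity of the derivatives of $f$. They give
\begin{equation}\label{eq:xstep}
z_k(x,y)=g\,h_{\delta_k(x)}\,z_{k-1}(x,y),
\end{equation}
and, when $|y'-y|\le2^{-k}$,
\begin{equation}\label{eq:ystep}
z_k(x,y')=g'\,u_r\,z_k(x,y),\qquad
r=\frac{f_y(x_k,y)}{f_x(x_k,y)}\,2^k(y'-y).
\end{equation}
Here $g,g'\in G$ tend to the identity as $k\to\infty$, uniformly in
$x,y,y'$.

The point $z_k(x,y)$ is also the image of $a^ku_{f(x,y)}p$ under an
element of a fixed compact subset of $G$. Hence $f^{-1}B(p)$ is an
increasing union of sets of the form
$$
E=\{(x,y):\ z_k(x,y)\in K_0\text{ for all }k\ge0\},
$$
with $K_0\subset X$ compact. It suffices to prove that
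$(\mu\times\mu')(E)\le1-\kappa$. Let $K$ be the closed
$1$-neighborhood of $K_0$.

Put
$$
\nu_k(x)=\int\delta_{z_k(x,y)}\,d\mu'(y),\qquad
\omega_k(x)=\big(\delta_k(x),\dots,\delta_1(x),0,0,\dots;\nu_k(x)\big)\in\Omega,
$$
where $\delta_z$, for a point $z$, is the Dirac mass. Note that
$\omega_k(x)$ depends only on the first $k$ digits of $x$. Let $P_n$ be
the average over $0\le k<n$ of the distributions of $\omega_k$ under
$\mu$. Passing to a subsequence of the $n_j$ in \eqref{eq:overlap}, we
may assume that $P_{n_j}$ converges to a probability measure $P$. By
\eqref{eq:xstep}, the distance between $T\omega_k(x)$ and
$\omega_{k-1}(x)$ tends to zero uniformly. Therefore $P$ is
$T$-invariant. Let $\nu^{\rm at}_\omega$ denote the atomic part of
$\nu_\omega$.

\begin{claim}\label{cl:bounded}
$\displaystyle(\mu\times\mu')(E)\le
P(\Omega\sm\Omega_+)+\int_{\Omega_+}\nu_\omega^{\rm at}(K)\,dP$.
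\end{claim}

Let $Y_N$ be the closed set of points $\zeta\in\Omega\times\bX$ with
$\hT^i\zeta\in\Omega\times K$ for $0\le i\le N$, and let
$Y=\bigcap_NY_N$. By \eqref{eq:xstep}, for fixed $N$ and all large $k$
we have $(\omega_k(x),z_k(x,y))\in Y_N$ whenever $(x,y)\in E$. The
distributions of these points under $\mu\times\mu'$, averaged over
$k<n_j$, converge to $\int\delta_\omega\times\nu_\omega\,dP$. As $Y_N$
is closed, the limit gives it mass at least $(\mu\times\mu')(E)$.
Letting $N\to\infty$, we obtain
$$
(\mu\times\mu')(E)\le\int\nu_\omega(Y_\omega)\,dP,\qquad
Y_\omega=\{z:(\omega,z)\in Y\}\subset K .
$$
If $z\in Y_\omega$, then \eqref{eq:iterate} shows that every $a^{-n}z$,
$n\ge0$, lies in the compact set $\{u_s:0\le s\le1\}K$. The action of
$a$ on $X$ is ergodic and $X$ is not compact, so $Y_\omega$ has Haar
measure zero. Theorem \ref{thm:rigidity} now gives
$\nu_\omega(Y_\omega)\le\nu^{\rm at}_\omega(K)$ almost everywhere on
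$\Omega_+$, and the claim follows.

\begin{claim}\label{cl:entropy}
$\displaystyle\int_{\Omega_+}\big(1-\nu_\omega^{\rm at}(K)\big)\,dP\ge\kappa$.
\end{claim}

The idea is that branching of $\mu$ puts $\omega$ in $\Omega_+$, while
branching of $\mu'$ prevents atoms. Fix $R,L\in\N$ and $\vre>0$.

We begin with $\mu'$. For $\nu\in\mathcal M$ let
$$
\Phi(\nu)=\max_{v_1,\dots,v_R\in K}\ \int_X
\max_{1\le i\le R}\big(1-2^Ld(z,v_i)\big)^+\,d\nu(z).
$$
This is a continuous function $\mathcal M\to[0,1]$. It is at least
$A_R(\nu)$, the total mass of the $R$ heaviest atoms of $\nu$ in $K$.

Fix $x$, and let $v_1,\dots,v_R$ attain the maximum for $\nu_k(x)$.
Consider the set
$$
V=\big\{y:\ d(z_k(x,y),v_i)<2^{-L}\text{ for some }i\big\}.
$$
It has $\mu'(V)\ge\Phi(\nu_k(x))$. There is $r_0>0$ such that
$d(u_rz,z)\ge|r|/C_1$ for $|r|\le r_0$ and all $z$ within distance $1$
of $K$. Here and below, $r_0$ and the $C_i$ depend only on $K$ and $f$.
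Divide a dyadic interval of length $2^{-k}$ into $C_2$ pieces, on each
of which the number $r$ in \eqref{eq:ystep} is at most $r_0$ in absolute
value. Let $k$ be large in terms of $L$. If two points $y,y'$ of one
piece are both sent within $2^{-L}$ of $v_i$, then \eqref{eq:ystep}
forces $|y-y'|\le C_32^{-k-L}$. Thus, inside each dyadic interval of
length $2^{-k}$, the set $V$ meets at most $C_4R$ dyadic intervals of
length $2^{-k-L}$. Conditioning on whether $y\in V$ gives
$$
H_{k+L}(\mu')-H_k(\mu')\le1+\log_2(C_4R)+L\big(1-\mu'(V)\big).
$$
So for all large $k$ and all $x$,
\begin{equation}\label{eq:cloud}
e_{k,L}(\mu')\le1-\Phi(\nu_k(x))+\frac{c_R}L,\qquad c_R=1+\log_2(C_4R).
\end{equation}

We turn to $\mu$. Given a continuous function
$\varphi_1:\Omega\to(0,1)$, put $\varphi_0=1-\varphi_1$ and
$$
J(\omega)=-\log_2\varphi_{\xi_0}(T\omega).
$$
By \eqref{eq:determined} we can choose $\varphi_1$ so that
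$\int_{\Omega\sm\Omega_+}J\,dP<\vre$. To do so, truncate the
$\{0,1\}$-valued function in \eqref{eq:determined} to take values in
$[\tau,1-\tau]$ for a small $\tau>0$, and approximate it in $L^1(P)$ by
continuous functions with the same range. Then choose a continuous
$W:\Omega\to[0,1]$ with
$$
\big(1+\|J\|_\infty\big)\,\big\|W-1_{\Omega_+}\big\|_{L^1(P)}<\vre .
$$

Let $e_{k,L}(x)\in[0,1]$ be $1/L$ times the entropy of
$(\delta_{k+1},\dots,\delta_{k+L})$ for $\mu$ conditioned on the first
$k$ digits of $x$. Its integral is $e_{k,L}(\mu)$. Once those $k$ digits
are fixed, the product
$\prod_{i=1}^L\varphi_{\delta_{k+i}}(\omega_{k+i-1})$ is a probability
distribution on the next $L$ digits. Gibbs' inequality therefore gives
$$
e_{k,L}(x)\le\frac1L\sum_{i=1}^L
\mathbb E_\mu\big(-\log_2\varphi_{\delta_{k+i}}(\omega_{k+i-1})
\,\big|\,\delta_1,\dots,\delta_k\big)(x).
$$
Multiply by $1-W(\omega_k(x))$, integrate, and average over $k<n_j$.
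The points $T\omega_{k+i}$ and $T^i\omega_{k+i}$ are uniformly
asymptotic to $\omega_{k+i-1}$ and $\omega_k$ respectively, and
$\Omega_+$ is invariant. Hence
\begin{multline}\label{eq:driver}
\limsup_{j\to\infty}\frac1{n_j}\sum_{k<n_j}
\int\big(1-W(\omega_k(x))\big)\,e_{k,L}(x)\,d\mu(x)\\
\le\frac1L\sum_{i=1}^L\int(1-W\circ T^i)\,J\,dP\le2\vre .
\end{multline}

By \eqref{eq:cloud}, for large $k$ we have
$$
e_{k,L}(x)\,e_{k,L}(\mu')\le
W(\omega_k(x))\big(1-\Phi(\nu_k(x))\big)
+\big(1-W(\omega_k(x))\big)e_{k,L}(x)+\frac{c_R}L .
$$
Integrate this, average over $k$, and use \eqref{eq:driver} together
with $\Phi\ge A_R$. The result is
$$
\limsup_{j\to\infty}\frac1{n_j}\sum_{k<n_j}e_{k,L}(\mu)e_{k,L}(\mu')
\le\int_{\Omega_+}\big(1-A_R(\nu_\omega)\big)\,dP+3\vre+\frac{c_R}L .
$$
Let $L\to\infty$, then $R\to\infty$ and $\vre\to0$. In view of
\eqref{eq:overlap}, this proves the claim.

\medskip

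Claims \ref{cl:bounded} and \ref{cl:entropy} give
$(\mu\times\mu')(E)\le1-\kappa$, so (i) is proved.

\medskip

For the next two parts, recall that the lower local dimension of $\mu$
is almost everywhere at least $\dim\mu$. By Fatou's lemma,
$\liminf_n H_n(\mu)/n\ge\dim\mu$. The sum $\sum_{k<n}e_{k,L}(\mu)$
telescopes to $H_n(\mu)+O(L)$. Thus for each $L$,
\begin{equation}\label{eq:mean}
\liminf_{n\to\infty}\frac1n\sum_{k<n}e_{k,L}(\mu)\ge\dim\mu .
\end{equation}
By the Cauchy--Schwarz inequality, $\mu$ has overlap at least
$(\dim\mu)^2$ with itself. This gives (ii).

For (iii), put $\kappa=(\sum_i\dim\mu_i-1)/\binom r2>0$. Consider a
dyadic cube of positive measure. Conditioning on it replaces each
$\mu_i$ by a normalized restriction $\tilde\mu_i$ with
$\dim\tilde\mu_i\ge\dim\mu_i$. For $t_1,\dots,t_r\in[0,1]$ one has
$$
\sum_{i<i'}t_it_{i'}\ge\sum_it_i-1,
$$
since the difference is affine in each variable and nonnegative at the
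vertices of the cube. Choose a sequence $n_j$ along which the averages
in \eqref{eq:overlap} converge for every $L$ and every pair
$\tilde\mu_i,\tilde\mu_{i'}$. By \eqref{eq:mean}, for each $L$ one of
the limits with $i<i'$ is at least $\kappa$. The same pair occurs for
infinitely many $L$, so it has overlap at least $\kappa$. Freeze the
other variables and apply (i). We find that $f^{-1}B(p)$ has conditional
measure at most $1-\kappa$ in every dyadic cube of positive measure. By
martingale convergence it is null.

For (iv) we use a theorem of Furstenberg \cite{Furstenberg}; see also
\cite[Chapter 5]{Fraser}. It provides $b_j\ge1$ and $s_j\in A$ such that
the sets $b_j(A-s_j)\cap[-1,1]$ converge in the Hausdorff metric to a
set $A'$ whose Hausdorff dimension is at least the Assouad dimension of
$A$. Let $K$ be a compact set containing $a_tu_sp$ for all $t\ge0$ and
$s\in A+A$. Put $p_j=a_{\log b_j}u_{2s_j}p\in K$. For
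$s,s'\in b_j(A-s_j)$ and $t\ge0$,
$$
a_tu_{s+s'}p_j=a_{t+\log b_j}\,u_{2s_j+(s+s')/b_j}\,p\in K .
$$
So $A'+A'\subset B(p')$ for any limit point $p'$ of the $p_j$. If
$\dim A'>0$, Frostman's lemma gives a measure of positive dimension on
$A'$. After an affine change of variable this contradicts (ii). \qed

\section{Application to continued fractions}\label{sec:appl}

In this section $\Gamma=\SL(2,\Z)$ and $p$ is the identity coset, so
that $B(p)=\Bad$.

\medskip

\noindent{\bf Proof of Theorem \ref{thm:sets}.}
Choose a compact interval not containing $0$ which meets $A$ in a set of
positive dimension, and an affine map $\phi$ from $[0,1]$ onto it. By
Frostman's lemma for Borel sets \cite[Chapter 8]{Mattila}, the set
$\phi^{-1}(A)\cap[0,1)$ carries a probability measure $\mu$ with
$\dim\mu>0$. Each of the functions
$$
f(x,y)=\phi(x)+\phi(y),\quad\phi(x)-\phi(y),\quad\phi(x)\phi(y),\quad
\phi(x)/\phi(y)
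$$
is admissible. By Theorem \ref{thm:precise}(ii), $f(x,y)\notin\Bad$ on a
set of pairs of positive $\mu\times\mu$-measure. For fixed $x$ there are
only countably many $y$ with $f(x,y)$ rational, and $\mu$ has no atoms.
So $f(x,y)$ is irrational for almost all of these pairs. The statement
about groups follows by taking $A$ to be the set of nonzero elements.
\qed

\medskip

\noindent{\bf Proof of Corollary \ref{cor:digits}.}
Let $\alpha>0$ be the upper density of $S$. Distribute the elements of
$S$, in increasing order, alternately between two sets $S_1$ and $S_2$.
Let $\mu_i$ be the distribution of $\sum_{n\in S_i}\vre_n2^{-n}$. Then
$$
e_{k,L}(\mu_i)=\frac{\#\big(S_i\cap(k,k+L]\big)}L
\ge\frac{\#\big(S\cap(k,k+L]\big)-1}{2L}.
$$
Take $n_j$ along which the upper density is attained. By the
Cauchy--Schwarz inequality, $\mu_1$ and $\mu_2$ have overlap at least
$\alpha^2/4$. Theorem \ref{thm:precise}(i), with $f(x,y)=b'+b(x+y)$,
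shows that the number in the corollary belongs to $\Bad$ with
probability at most $1-\alpha^2/4$.

Conditioning on the digits $\vre_n$ with $n\le N$ only changes $b'$ and
removes finitely many elements from $S$. So the same bound holds for all
these conditional probabilities. By martingale convergence the
probability is zero. \qed

\medskip

We end with the example announced in the introduction. It uses
McMullen's absolutely winning sets \cite{McMullen}. Such sets have
dimension one, and the class is preserved by countable intersections, by
bi-Lipschitz homeomorphisms of $\R$, and by removing countably many
points. The set $\Bad$ is absolutely winning. So is $R^{-1}(\Bad)$ for
every nonconstant real rational function $R$: finitely many moves of the
game exclude the poles and critical points, and after that $R$ is
bi-Lipschitz on the interval in play.

Assume the continuum hypothesis, and list the $G_\delta$ sets of
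dimension less than one as $N_\iota$, $\iota<\omega_1$. Suppose that
numbers $x_{\iota'}$ have been chosen for all $\iota'<\iota$, and let
$F_\iota$ be the countable field they generate. Choose
$x_\iota\notin N_\iota$, transcendental over $F_\iota$, such that
$R(x_\iota)\in\Bad$ for every nonconstant rational function $R$ with
coefficients in $F_\iota$. Every irrational element of the field
$\bigcup_\iota F_\iota$ is then badly approximable. This field lies in
no $N_\iota$, so it has dimension one.

\end{document}
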